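\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathfrak S}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathrm H}
\newcommand{\M}{\mathsf M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}

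\begin{document}

\title[Schur--Weyl duality and Specht filtrations]{Schur--Weyl duality and Specht filtrations:\\ Foulkes modules and permutation invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Schur--Weyl duality to determine which permutation modules for the symmetric group have a Specht filtration in characteristic $p\geq5$. They are those whose point stabilisers have Cohen--Macaulay rings of invariants, and we classify the permutation groups with this property in every characteristic. In particular, for $p\geq5$ the Foulkes module of $\W_m\wr\W_n$ has a Specht filtration if and only if $m\leq2$ or $n<p$.
\end{abstract}

\maketitle

\section*{Introduction}

In positive characteristic a permutation module for the symmetric group is rarely a direct sum of Specht modules, and the natural substitute for such a decomposition is a \emph{Specht filtration}. Let $k$ be an algebraically closed field of characteristic $p>0$. For $G\leq\W_d$ we put $\M(G)=\ind_G^{\W_d}k$. James \cite{James} constructed a Specht filtration of $\M(G)$ when $G$ is a Young subgroup, and Paget \cite{Paget} did so for $G=\W_2\wr\W_n$. Wildon \cite{Wildon} found a permutation module in characteristic $3$ with no Specht filtration, and raised the question of how common such modules are. The question has remained open even for the \emph{Foulkes modules} $\M(\W_m\wr\W_n)$, whose ordinary characters encode the plethysm coefficients. Our first theorem answers it for these modules.

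\begin{thmA}
Let $p\geq5$. The Foulkes module $\M(\W_m\wr\W_n)$ has a Specht filtration if and only if $m\leq2$ or $n<p$.
\end{thmA}

Our method has a parallel in the work of Bowman and Paget \cite{BP} in characteristic zero. They apply to the Foulkes module the functor
\[
\cF_r=\Hom_{\W_d}(-,(k^d)^{\otimes r})
\]
arising from Schur--Weyl duality with the partition algebra. The image has a basis of orbit sums, and they read off the plethysm coefficients from a single layer, which is built from stabilisers of set-partitions. The orbit basis exists over every field, but their last step requires semisimplicity. Our functor coincides with theirs symmetrised and summed over $r$, and yields a module over the ring of symmetric polynomials. We show that $M$ has a Specht filtration precisely when this module is free, and that freeness can again be read off from a single layer for each set-partition (Theorem \ref{criterion}). This criterion applies to all $k\W_d$-modules.

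For permutation modules we can turn the criterion into group theory. Let $\sigma\in G$ have order $p$, and let $t(\sigma)$ be its number of $p$-cycles. Let $G_\sigma$ be the group of elements of $G$ which map every orbit of $\sigma$ to itself (and so fix every fixed point of $\sigma$). Let $e(\sigma)$ be the number of powers of $\sigma$ which are conjugate to $\sigma$ in $G_\sigma$. We call $\sigma$ \emph{minimal} if $p^2$ does not divide $|G_\sigma|$, and \emph{admissible} if it is minimal and
\begin{equation}\label{dagger}\tag{$\dagger$}
t(\sigma)(p-1)\leq 2e(\sigma).
\end{equation}
Since $e(\sigma)$ divides $p-1$, an admissible element has at most two $p$-cycles. Theorem A is a special case of the following classification.

\begin{thmB}
Let $G\leq\W_d$. For $p\geq5$ the following are equivalent.
\begin{itemize}
\item[$(i)$] The module $\M(G)$ has a Specht filtration.
\item[$(ii)$] The ring $k[x_1,\dots,x_d]^G$ is Cohen--Macaulay.
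\item[$(iii)$] Every minimal element of $G$ is admissible.
\item[$(iv)$] The groups $G_\sigma$, for $\sigma$ admissible, generate a subgroup of index prime to $p$.
\end{itemize}
Moreover, $(ii)$ and $(iv)$ are equivalent for every $p$, and $(ii)$ and $(iii)$ are equivalent for every odd $p$.
\end{thmB}

For $p\leq3$ condition $(ii)$ still implies $(i)$, but the converse is false (Remark \ref{small}). We do not classify the permutation modules with a Specht filtration in these two characteristics.

\subsection*{Invariant theory}
Theorem B also settles the problem of deciding which permutation groups have Cohen--Macaulay invariants in a given characteristic. Kemper \cite{Kemper1} solved this problem when $p^2$ does not divide $|G|$. Blum-Smith and Marques \cite{BM} determined the groups whose invariants are Cohen--Macaulay in all characteristics at once. Theorem B treats each prime separately, with no restriction on $G$. Its proof does not use the classification of finite simple groups.

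\subsection*{An example}
Let $p=d=5$, and let $G$ be the cyclic, dihedral or affine group on five points. A $5$-cycle $\sigma\in G$ has $G_\sigma=G$, and $e(\sigma)=1,2,4$ respectively. Thus \eqref{dagger} fails for the cyclic group and holds for the other two. To see what goes wrong, induce the four linear characters of the affine group to $\W_5$. Their direct sum is $\M(C_5)$. Two of the summands are the sum of a one-dimensional module and a projective Specht module, and these two make up the permutation module of the dihedral group. The other two are ${\sf S}(3,1^2)$ and its dual, and the dual has no Specht filtration.

Now let $G=\W_3\wr\W_5$, acting on a $5\times3$ array and permuting the rows. Let $\sigma$ rotate the five rows. Its orbits are the three columns, so $G_\sigma\cong\W_5$, $t(\sigma)=3$ and $e(\sigma)=4$. Since $12>8$, this Foulkes module has no Specht filtration in characteristic $5$.

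\subsection*{The structure of the paper}
Section \ref{sec1} fixes notation and reviews earlier work, and Section \ref{sec2} states the results on the Schur algebra that we need. In Section \ref{sec3} we define our functor and compare it with that of Bowman and Paget, and in Section \ref{sec4} we prove the criterion for a Specht filtration. Section \ref{sec5} applies it to stabilisers of set-partitions, which is where \eqref{dagger} arises. We prove Theorem B in Section \ref{sec6} and deduce Theorem A in Section \ref{sec7}.

\section{Specht filtrations and permutation invariants}\label{sec1}

We write ${\sf S}(\lambda)$ for the Specht module of \cite{James}. A \emph{Specht filtration} of a finite-dimensional $k\W_d$-module is a filtration whose successive quotients are Specht modules. Hemmer and Nakano \cite{HN} showed that the multiplicities in such a filtration are well defined when $p\geq5$, and Hemmer \cite{Hemmer} gave two sufficient conditions for a filtration to exist. Foulkes modules have been used to calculate decomposition numbers \cite{GW}. Their Specht filtrations appear as a hypothesis in Paul's work on restricting cell modules of the partition algebra \cite{Paul}, which also exhibits a twisted Foulkes module with no such filtration.

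Let $\Lambda$ be a set-partition of $\{1,\dots,d\}$. We let $\W_\Lambda$ denote the Young subgroup preserving each block of $\Lambda$, and for $G\leq\W_d$ we set $G_\Lambda=G\cap\W_\Lambda$. Thus $G_\sigma=G_\Lambda$, where $\Lambda$ is the set of orbits of $\sigma$. The \emph{value-type} of a $d$-tuple is the set-partition recording which of its entries are equal. A tuple of value-type $\Lambda$ has stabiliser $G_\Lambda$ in $G$. We call the modules $\M(\W_\Lambda)$ \emph{Young permutation modules}. Put
\[
R=k[x_1,\dots,x_d],\qquad A=R^{\W_d},\qquad A_\Lambda=R^{\W_\Lambda},
\]
\[
\varepsilon_\Lambda=\sum_{w\in\W_\Lambda}\operatorname{sgn}(w)w,\qquad
\nu(\Lambda)=\sum_{B\in\Lambda}\binom{|B|}{2}.
\]
If $\Gamma$ refines $\Lambda$, then $A_\Gamma$ is a free $A_\Lambda$-module with generators in degrees at most $\nu(\Lambda)-\nu(\Gamma)$. The degree $\nu(\Lambda)$ component of $R\otimes_{A_\Lambda}k$ is one-dimensional and affords the sign representation of $\W_\Lambda$. These classical facts hold over $\mathbb Z$, and hence over $k$.

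\begin{defn}
We say that $G\leq\W_d$ is \emph{Cohen--Macaulay} if the ring $R^G$ is Cohen--Macaulay or, equivalently, if $R^G$ is a free $A$-module.
\end{defn}

The following theorem rests on the work of Lange \cite{Lange}. We need it only for $p\leq3$.

\begin{thm}[{\cite{BM}}]\label{BMthm}
A permutation group is Cohen--Macaulay over every field if and only if it is generated by transpositions, double transpositions and $3$-cycles.
\end{thm}

\section{The Schur algebra}\label{sec2}

Let $V$ be a vector space of dimension at least $d$, and let $\W_d$ act on $V^{\otimes d}$ by place permutation. This module is a direct sum of Young permutation modules, each of which occurs. Let $S=\End_{\W_d}(V^{\otimes d})$ be the Schur algebra and set
\[
\cG(M)=\Hom_{\W_d}(M,V^{\otimes d}).
\]
The algebra $S$ is quasi-hereditary, and its standard modules are the Weyl modules. In every characteristic,
$\varepsilon_\Lambda V^{\otimes d}\cong\bigotimes_{B\in\Lambda}\bigwedge^{|B|}V$.

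\begin{thm}[{\cite{Donkin,Ringel}}]\label{tilting}
The indecomposable tilting $S$-modules are the indecomposable summands of the modules $\varepsilon_\Lambda V^{\otimes d}$. A finite-dimensional $S$-module $X$ has a Weyl filtration if and only if $\Ext^i_S(X,T)=0$ for all $i>0$ and all tilting modules $T$. In this case there is an exact sequence $0\to X\to T^0\to\dots\to T^s\to0$ in which each $T^j$ is tilting.
\end{thm}

\begin{thm}[{\cite{KN,HN}}]\label{HNthm}
If $\cG(M)$ has a Weyl filtration, then $M$ has a Specht filtration. The converse holds for $p\geq5$.
\end{thm}

The cited papers state Theorem \ref{HNthm} in terms of dual Specht filtrations of $M^*$.

\section{Schur--Weyl duality}\label{sec3}

Now let $\W_d$ act diagonally on $(k^d)^{\otimes r}$. This action commutes with that of the partition algebra $P_r(d)$, so $\cF_r(M)$ is a $P_r(d)$-module. We take fixed points under the group $\W_r\subset P_r(d)$. The $\W_r$-orbit sums in tensor space are labelled by the monomials of degree $r$, and $\W_d$ permutes them as it permutes the monomials. Therefore
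\[
\bigoplus_{r\geq0}\cF_r(M)^{\W_r}\cong\Hom_{\W_d}(M,R).
\]

\begin{defn}
We set $\cF(M)=\Hom_{\W_d}(M,R)$. This is a finitely generated graded module over $A=\cF(k)$.
\end{defn}

By Frobenius reciprocity, $\cF(\M(G))\cong R^G$, with a basis of orbit sums which does not depend on $k$.

\begin{eg}
For $G=\W_m\wr\W_n$ with $m,n\geq r$, the basis of $\cF_r(\M(G))$ in \cite{BP} is labelled by the pairs of set-partitions of $\{1,\dots,r\}$ in which the first refines the second. For $r=2$ there are three pairs. They give the sum of the squares of the variables, the sum of the products of two distinct variables in the same row, and the sum of the products of two variables in different rows.
\end{eg}

The next proposition compares the two functors $\cF$ and $\cG$.

\begin{prop}\label{free}
If $\cG(M)$ has a Weyl filtration, then $\cF(M)$ is a free $A$-module.
\end{prop}

\begin{proof}
For an $S$-module $X$, define the graded $A$-module
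\[
\cE(X)=\Hom_{\W_d}(V^{\otimes d},R)\otimes_SX.
\]
Each homogeneous component of $R$ is a direct sum of Young permutation modules, and these are summands of $V^{\otimes d}$. It follows that $\cE$ is exact, that composition gives an isomorphism $\cE(\cG(M))\cong\cF(M)$, and that evaluation gives an $\W_d$-equivariant isomorphism $\cE(V^{\otimes d})\cong R$.

By exactness, $\cE(\varepsilon_\Lambda V^{\otimes d})\cong\varepsilon_\Lambda R$. The bialternant formula for Schur polynomials shows that $\varepsilon_\Lambda R$ is the free $A_\Lambda$-module generated by the product of the Vandermonde determinants of the blocks. Hence it is free over $A$, and so $\cE$ sends tilting modules to projective $A$-modules. Applying $\cE$ to the exact sequence of Theorem \ref{tilting} gives a finite coresolution of $\cF(M)$ by projective modules. Such a sequence splits. Thus $\cF(M)$ is projective and, being graded, it is free.
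\end{proof}

\section{The top layer}\label{sec4}

We now prove the converse of Proposition \ref{free}. Fix $M$ and put $U=M^*$, so that $\cF(M)=(R\otimes U)^{\W_d}$ and $\cG(M)=(V^{\otimes d}\otimes U)^{\W_d}$.

\subsection{Two complexes}
The natural map $\bigoplus_\Gamma\M(\W_\Gamma)\otimes U^{\W_\Gamma}\to U$ is surjective on $\W_\Gamma$-fixed points for every $\Gamma$. Repeating this construction with the kernel, we obtain a resolution $Y_\bullet\to U$ by finite direct sums of Young permutation modules, which stays exact on taking fixed points under any Young subgroup. Consequently
\begin{equation}\label{exact}
(Z\otimes Y_\bullet)^{\W_\Lambda}\longrightarrow(Z\otimes U)^{\W_\Lambda}\longrightarrow0
\end{equation}
is exact whenever $Z$ is a direct sum of modules $\ind_{\W_\Gamma}^{\W_\Lambda}k$. By Mackey's formula, the restriction of each $Y_i$ to $\W_\Lambda$ is itself such a direct sum. We note that
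\begin{equation}\label{eps}
\dim\varepsilon_\Lambda\ind_{\W_\Gamma}^{\W_\Lambda}k=
\begin{cases}1&\text{if }\W_\Gamma=1,\\0&\text{otherwise.}\end{cases}
\end{equation}

The reflecting hyperplanes of $\W_\Lambda$ divide $\RR^d$ into relatively open cones. The stabiliser in $\W_\Lambda$ of a cone is a Young subgroup, and it fixes the cone pointwise. We may therefore orient the cones invariantly. Let $D^\bullet_\Lambda$ be the cellular cochain complex which computes the compactly supported cohomology $\HH^*_c(\RR^d)$ from these cones. Here and below, coefficients are in $k$ unless stated otherwise. We define
\[
C^\bullet_\Lambda(U)=(D^\bullet_\Lambda\otimes U)^{\W_\Lambda}.
\]
For $L\leq\W_\Lambda$ each closed cone embeds in $\RR^d/L$, and the $L$-orbit sums of cones form a basis for the cochains of this quotient. Hence
\begin{equation}\label{cells}
\HH^j\big(C^\bullet_\Lambda(\ind_L^{\W_\Lambda}k)\big)\cong\HH^j_c(\RR^d/L).
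\end{equation}

\begin{prop}\label{layer}
For every set-partition $\Lambda$ and every $i\geq0$, the following spaces have the same dimension:
\[
\Ext^i_S(\cG(M),\varepsilon_\Lambda V^{\otimes d}),\qquad
\Tor_i^{A_\Lambda}\big((R\otimes U)^{\W_\Lambda},k\big)_{\nu(\Lambda)},\qquad
\HH^{d-i}(C^\bullet_\Lambda(U)).
\]
\end{prop}

\begin{proof}
We compare each space with $\HH_i(\varepsilon_\Lambda Y_\bullet)$. Throughout, $Y$ denotes a finite direct sum of Young permutation modules.

The $S$-module $\cG(Y^*)$ is projective, and evaluation gives an isomorphism of $k\W_d$-modules $Y^*\cong\Hom_S(\cG(Y^*),V^{\otimes d})$. Indeed, both statements hold for $Y^*=V^{\otimes d}$ and pass to summands. By projectivity,
\[
\Hom_S(\cG(Y^*),\varepsilon_\Lambda V^{\otimes d})\cong\varepsilon_\Lambda Y^*\cong(\varepsilon_\Lambda Y)^*,
\]
naturally in $Y$. By \eqref{exact}, $\cG(Y_\bullet^*)$ is a projective resolution of $\cG(M)$. So the first space is dual to $\HH_i(\varepsilon_\Lambda Y_\bullet)$.

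Next, $(R\otimes\ind_{\W_\Gamma}^{\W_\Lambda}k)^{\W_\Lambda}\cong A_\Gamma$. Thus \eqref{exact} with $Z=R$ is a graded free resolution over $A_\Lambda$. Consider the natural map
\[
\big((R\otimes Y)^{\W_\Lambda}\otimes_{A_\Lambda}k\big)_{\nu(\Lambda)}\longrightarrow
(R\otimes_{A_\Lambda}k)_{\nu(\Lambda)}\otimes Y\cong Y.
\]
We claim that it is injective with image $\varepsilon_\Lambda Y$. It suffices to check this on a summand $\ind_{\W_\Gamma}^{\W_\Lambda}k$. If $\W_\Gamma\neq1$, then the source is zero because $\nu(\Gamma)>0$, in agreement with \eqref{eps}. If $\W_\Gamma=1$, then the source is spanned by the class of $\sum_w wf\otimes w$, where the class of $f$ spans $(R\otimes_{A_\Lambda}k)_{\nu(\Lambda)}$. This element is sent to $\sum_w\operatorname{sgn}(w)w$. The claim follows, and so the second space is isomorphic to $\HH_i(\varepsilon_\Lambda Y_\bullet)$.

Finally, $\RR^d/\W_\Gamma$ is homeomorphic to a closed half-space unless $\W_\Gamma=1$. By \eqref{cells} and \eqref{eps}, the cohomology of $C^\bullet_\Lambda(Y)$ is concentrated in degree $d$, where it has the same dimension as $\varepsilon_\Lambda Y$. Evaluating cochains on one chamber and its walls gives
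\[
\HH^d(C^\bullet_\Lambda(Y))\cong Y\Big/\sum_sY^s,
\]
where $s$ runs over the reflections in the walls. Since $\varepsilon_\Lambda$ is a left multiple of $1-s$, it kills each $Y^s$. It therefore induces a natural surjection, and hence an isomorphism, from this quotient to $\varepsilon_\Lambda Y$. By \eqref{exact}, $C^j_\Lambda(Y_\bullet)$ resolves $C^j_\Lambda(U)$ for each $j$. The two spectral sequences of the double complex $C^\bullet_\Lambda(Y_\bullet)$ now identify the third space with $\HH_i(\varepsilon_\Lambda Y_\bullet)$.
\end{proof}

\subsection{A criterion for Specht filtrations}

\begin{thm}\label{criterion}
For a finite-dimensional $k\W_d$-module $M$, the following are equivalent.
\begin{itemize}
\item[$(a)$] The $S$-module $\cG(M)$ has a Weyl filtration.
\item[$(b)$] The $A$-module $\cF(M)$ is free.
\item[$(c)$] We have $\HH^j(C^\bullet_\Lambda(M^*))=0$ for all $\Lambda$ and all $j<d$.
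\end{itemize}
These conditions imply that $M$ has a Specht filtration, and for $p\geq5$ they are equivalent to it.
\end{thm}

\begin{proof}
Proposition \ref{free} shows that $(a)$ implies $(b)$. Proposition \ref{layer} and Theorem \ref{tilting} show that $(c)$ implies $(a)$. The last sentence is Theorem \ref{HNthm}.

Assume $(b)$ and choose $\xi\in k^d$ of value-type $\Lambda$. Let $\widehat A$ be the completion of $A$ at the image of $\xi$. Then $R\otimes_A\widehat A$ is the product of the completions of $R$ at the points in the orbit of $\xi$. Fixed points commute with flat base change, so
\[
\widehat A\cong(\widehat R_\xi)^{\W_\Lambda},\qquad
\cF(M)\otimes_A\widehat A\cong(\widehat R_\xi\otimes U)^{\W_\Lambda}.
\]
Translation by $\xi$ commutes with $\W_\Lambda$. It identifies the right-hand sides with the completions of $A_\Lambda$ and $(R\otimes U)^{\W_\Lambda}$ at the origin. The second is free over the first, and hence $\Tor_i^{A_\Lambda}((R\otimes U)^{\W_\Lambda},k)=0$ for $i>0$. Now $(c)$ follows from Proposition \ref{layer}.
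\end{proof}

\begin{cor}\label{top}
A group $G\leq\W_d$ is Cohen--Macaulay if and only if
\[
\HH^j_c(\RR^d/G_\Lambda)=0\quad\text{for all $\Lambda$ and all $j<d$.}
\]
For $p\geq5$, this holds if and only if $\M(G)$ has a Specht filtration.
\end{cor}

\begin{proof}
Apply Theorem \ref{criterion} to the self-dual module $\M(G)$, and use Mackey's formula and \eqref{cells}.
\end{proof}

\begin{rmk}
The comparison of the first and third spaces in Proposition \ref{layer} is a form of the known calculation of extensions with exterior powers by bar complexes; see Touz\'e \cite{Touze}. The vanishing in Corollary \ref{top} says that the quotient of the Coxeter complex by $G$ is Cohen--Macaulay over $k$. That this is sufficient for $R^G$ to be Cohen--Macaulay is due to Garsia and Stanton \cite{GS} and to Reiner \cite[Appendix]{Hersh}. The passage to stabilisers by completion is also standard for rings of invariants; see \cite{Kemper2}.
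\end{rmk}

\section{Stabilisers of set-partitions}\label{sec5}

By the \emph{diagonal} $\W_n$ we mean $\W_n$ acting in the same way on two disjoint copies of $\{1,\dots,n\}$.

\begin{lem}\label{closure}
The following groups are Cohen--Macaulay:
\begin{itemize}
\item[$(a)$] the subgroups $G_\Lambda$ of a Cohen--Macaulay group $G$;
\item[$(b)$] any group with a Cohen--Macaulay subgroup of index prime to $p$;
\item[$(c)$] any direct product of Cohen--Macaulay groups acting on disjoint sets;
\item[$(d)$] Young subgroups, the alternating group $\Alt_d$, and the diagonal $\W_n$.
\end{itemize}
\end{lem}

\begin{proof}
Part $(a)$ is immediate from Corollary \ref{top}, and $(c)$ follows from it by the K\"unneth formula. If $L\leq G$ has index prime to $p$, then the relative trace makes $R^G$ a direct summand of the $A$-module $R^L$. This proves $(b)$.

We know that $A_\Lambda$ is free over $A$. If $G=\Alt_d$ and $\W_\Lambda\neq1$, then $\RR^d/G_\Lambda$ consists of two closed chambers of $\W_\Lambda$ glued along their boundaries, and so it is homeomorphic to $\RR^d$. If $G$ is the diagonal $\W_n$, then $G_\Lambda$ is a Young subgroup of $\W_n$ acting on $\RR^{2n}=\mathbb C^n$. The elementary symmetric polynomials of its blocks identify the quotient with $\mathbb C^n$. So $(d)$ follows from Corollary \ref{top}.
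\end{proof}

We need two facts about a finite group $Q$ with a non-trivial Sylow $p$-subgroup $P$; see Swan \cite{Swan}. If $P$ is cyclic, then the least $i>0$ with $\HH^i(Q,k)\neq0$ is $2|N_Q(P):C_Q(P)|-1$. If $p=2$ and $P$ is generalised quaternion, then the $2$-period of $Q$ is $4$, and so $\HH^3(Q,k)\neq0$.

\begin{lem}\label{sphere}
Let $L\leq\W_d$ have a Cohen--Macaulay normal subgroup $K$ such that $p$ divides the order of $Q=L/K$. Let $\Sigma$ be the unit sphere in the orthogonal complement of $(\RR^d)^L$, and let $c$ be the dimension of this complement. Suppose that $|L_x:K_x|$ is prime to $p$ for every $x\in\Sigma$. Then the Sylow $p$-subgroups of $Q$ are cyclic or generalised quaternion. Moreover, $\HH^j_c(\RR^d/L)=0$ for all $j<d$ if and only if
\[
\HH^i(Q,k)=0\quad\text{for }0<i<c-1.
\]
\end{lem}

\begin{proof}
The space $\RR^d/L$ is the product of $\RR^{d-c}$ with the open cone on $\Sigma/L$. Hence
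\begin{equation}\label{cone}
\HH^{j}_c(\RR^d/L)\cong\widetilde\HH^{\,j-(d-c)-1}(\Sigma/L),
\end{equation}
and the same holds with $K$ in place of $L$. By Corollary \ref{top}, the reduced cohomology of the finite complex $X=\Sigma/K$ is concentrated in degree $c-1$. Its reduced rational cohomology is $\widetilde\HH^*(\Sigma;\mathbb Q)^K$. Comparing Euler characteristics, we find that $\dim\widetilde\HH^{c-1}(X)\leq1$.

The group $Q$ acts on $X$ with stabilisers $L_xK/K$ of order prime to $p$. Thus a Sylow $p$-subgroup of $Q$ acts freely, and $p$ divides the Euler characteristic of $X$. So $X$ is not acyclic, and it has the mod $p$ cohomology of a $(c-1)$-sphere. By Smith's theorem \cite[Chapter III]{Bredon}, $C_p\times C_p$ cannot act freely on such a complex. This proves the first assertion.

As the stabilisers have order prime to $p$, the cohomology of $X/Q=\Sigma/L$ is the equivariant cohomology $\HH^*_Q(X)$. The spectral sequence $\HH^a(Q,\HH^b(X))\Rightarrow\HH^{a+b}_Q(X)$ then gives $\HH^i(\Sigma/L)\cong\HH^i(Q,k)$ for $i<c-1$. The second assertion follows from \eqref{cone}.
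\end{proof}

The next proposition explains the inequality \eqref{dagger}. It falls within the case treated by Kemper \cite{Kemper1}, and we include a proof for completeness.

\begin{prop}\label{atom}
Let $\sigma\in G$ be minimal. Then $G_\sigma$ is Cohen--Macaulay if and only if $\sigma$ is admissible.
\end{prop}

\begin{proof}
Put $L=G_\sigma$. By Sylow's theorem, every element of order $p$ in $L$ has the same orbits as $\sigma$. Hence each $L_\Lambda$ either equals $L$ or has order prime to $p$. In the second case $\HH^j_c(\RR^d/L_\Lambda)=\HH^j_c(\RR^d)^{L_\Lambda}=0$ for $j<d$. To treat $L$ itself we apply Lemma \ref{sphere} with $K=1$ and $c=t(\sigma)(p-1)$. Its hypothesis holds because no element of order $p$ fixes a point of $\Sigma$. The first non-zero cohomology group of $L$ in positive degree lies in degree $2e(\sigma)-1$. So $L$ is Cohen--Macaulay if and only if $c-1\leq2e(\sigma)-1$.
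\end{proof}

\section{The structure of Cohen--Macaulay permutation groups}\label{sec6}

\begin{defn}
An \emph{atom} of $G$ is a subgroup $G_\sigma$ with $\sigma$ admissible. We let $G^\circ$ denote the normal subgroup of $G$ generated by its atoms.
\end{defn}

Every atom of $G$ is also an atom of $G^\circ$. We first show that $G^\circ$ is always Cohen--Macaulay, and then study its index.

\subsection{Groups generated by atoms}
Let $p$ be odd, and let $\sigma=\sigma_1\sigma_2$ be an admissible element with two $p$-cycles. Then $e(\sigma)=p-1$, so we can choose $\tau_\sigma\in G_\sigma$ conjugating $\sigma$ to $\sigma^a$, where $a$ is a primitive root modulo $p$. This element acts as a $(p-1)$-cycle on the support of each $\sigma_i$ and fixes all other points.

\begin{lem}\label{commutator}
In this situation $G$ contains no element $\sigma_2^b\rho$ such that $p\nmid b$ and the support of $\rho$ is disjoint from that of $\sigma$. The same holds with $\sigma_1$ in place of $\sigma_2$.
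\end{lem}

\begin{proof}
The commutator of $\tau_\sigma$ with such an element is $\sigma_2^{b(a-1)}\neq1$. Then $G_\sigma$ contains $\langle\sigma_1,\sigma_2\rangle$, which contradicts the minimality of $\sigma$.
\end{proof}

We shall use the following classical theorem, which goes back to Jordan.

\begin{thm}[{\cite[Theorems 13.9 and 13.10]{Wielandt}}]\label{jordan}
Let $p\geq5$ and $t\in\{1,2\}$. If a primitive group of degree $d$ contains a product of $t$ disjoint $p$-cycles, then either $d\leq tp+2$ or the group contains $\Alt_d$.
\end{thm}

\begin{prop}\label{generated}
If $G$ is generated by its atoms, then $G$ is Cohen--Macaulay.
\end{prop}

\begin{proof}
For $p=2$ an atom is generated by a transposition or a double transposition. For $p=3$ an atom is $\Alt_3$, $\W_3$, or a subgroup of $\W_3\times\W_3$ of order $6$ generated by double transpositions. Theorem \ref{BMthm} applies in both cases, so we assume that $p\geq5$ and $G\neq1$. We begin with three observations.

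First, if $p^2\nmid|G|$, then an atom has index prime to $p$. In this case we are done by Proposition \ref{atom} and Lemma \ref{closure}$(b)$.

Secondly, a block of imprimitivity of size at least $3$ is a whole orbit of $G$. Indeed, an admissible $\sigma$ moves at most $2p$ points and so cannot move such a block. The block is then a union of orbits of $\sigma$, and so $G_\sigma$ preserves it.

Thirdly, suppose that the group $G^O$ induced on an orbit $O$ contains a $p$-cycle. A $p$-cycle cannot preserve a partition of $O$ into pairs, so $G^O$ is primitive. By Theorem \ref{jordan}, either $|O|\leq p+2$, or $|O|\geq p+3$ and $G^O$ contains the alternating group. In both cases the subgroups of $G^O$ generated by a single $p$-cycle are conjugate, and a normal subgroup of order divisible by $p$ contains them all.

Join two orbits of $G$ if some atom moves points in both. Then $G$ is the direct product of the groups induced on the connected components, and each factor is generated by its atoms. By Lemma \ref{closure}$(c)$ we may assume that there is only one component.

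\smallskip\noindent\emph{Case 1: $G$ is intransitive.}
There is an admissible $\sigma=\sigma_1\sigma_2$ whose cycles lie in distinct orbits $O_1$ and $O_2$. Suppose that there are further orbits. Then one of them, $O_3$, is joined to $O_1$ or $O_2$, say to $O_2$. So some admissible element has one cycle in $O_2$ and the other in $O_3$. By the third observation, it has a conjugate $\sigma_2^b\rho$ with $\rho$ supported in $O_3$. This contradicts Lemma \ref{commutator}, and so there are exactly two orbits.

The kernel of $G\to G^{O_1}$ is a normal subgroup of $G^{O_2}$ which does not contain $\sigma_2$. Its order is therefore prime to $p$, and the same holds for the kernel of $G\to G^{O_2}$. If either orbit has size at most $p+2$, then $p^2\nmid|G|$. Otherwise each $G^{O_i}$ contains the alternating group and the odd permutation induced by $\tau_\sigma$, and both kernels are trivial. Thus $G^{O_1}\cong G\cong G^{O_2}$ are symmetric groups of the same degree $n\geq8$. Every automorphism of $\W_n$ is inner, so $G$ is a diagonal $\W_n$ and Lemma \ref{closure}$(d)$ applies.

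\smallskip\noindent\emph{Case 2: $G$ is primitive.}
If $G\geq\Alt_d$, then Lemma \ref{closure} applies, so assume not. If $G$ contains a $p$-cycle, then $d\leq p+2$ and $p^2\nmid|G|$. If it does not, then $d\leq2p+2$ by Theorem \ref{jordan}. In this degree any subgroup of order $p^2$ contains a $p$-cycle, and so again $p^2\nmid|G|$.

\smallskip\noindent\emph{Case 3: $G$ is transitive and imprimitive.}
By the second observation, $d=2n$ and $G\leq\W_2\wr\W_n$, and the group $\overline G$ induced on the $n$ pairs is primitive. An admissible $\sigma$ permutes $p$ pairs cyclically, and each of its two cycles meets each of these pairs once. Hence $G_\sigma$ acts in the same way on both cycles, and so $G\leq\Alt_d$. The kernel $K$ of $G\to\overline G$ is a $2$-group. If $n\leq p+2$, then $p^2\nmid|G|$. Otherwise $\overline G=\W_n$, by Theorem \ref{jordan} and because $\tau_\sigma$ induces a $(p-1)$-cycle. It now suffices to find a diagonal $\W_n$ in $G$, since its index will be $|K|$.

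We view $K$ as an $\W_n$-submodule of $\mathbb F_2^n$. If it contains a non-constant vector, then it contains all vectors of even weight. Comparing orders gives $G=(\W_2\wr\W_n)\cap\Alt_d$, which contains a diagonal $\W_n$. So we may assume that the identity is the only element of $K$ with a fixed point.

Number the pairs $1,\dots,n$. For a set $J$ of pairs with $p\leq|J|<n$, let $L_J\leq G$ be the subgroup fixing every point outside these pairs. Then $L_J$ embeds in the symmetric group on $J$. Its image is normal and contains a $(p-1)$-cycle, so it is the whole symmetric group. Take $J=\{1,\dots,n-1\}$ and let $\theta\in L_J$ be the involution inducing $(1,2)$. For $3\leq j<n$, the subgroup $L_{J\setminus\{j\}}$ also contains an element inducing $(1,2)$, and this element must be $\theta$. Hence $\theta$ is a double transposition interchanging the first two pairs. Choose conjugates $\theta_i$ of $\theta$ inducing $(i,i+1)$ for $1\leq i<n$. We can label the points of the pairs in turn so that $\theta_i=(i,i+1)(i',(i+1)')$. These elements generate a diagonal $\W_n$.
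\end{proof}

\subsection{The index of $G^\circ$}
Suppose that $p$ divides $|G:G^\circ|$. We pass to a smallest stabiliser which detects this, adapting a step in \cite{BM} to a fixed prime. Choose $\Lambda$ with as many blocks as possible such that $p$ divides $|G_\Lambda:(G^\circ)_\Lambda|$, and put
\[
L=G_\Lambda,\qquad K=(G^\circ)_\Lambda=L\cap G^\circ.
\]
If $g\in L\setminus K$ is a $p$-element, then its orbits form a refinement $\Gamma$ of $\Lambda$, and $p$ divides $|G_\Gamma:(G^\circ)_\Gamma|$. By the choice of $\Lambda$,
\begin{equation}\label{full}
\text{the orbits of every $p$-element of $L\setminus K$ are the blocks of $\Lambda$.}
\end{equation}
We derive a contradiction from this situation in each of the next two proofs.

\begin{prop}\label{odd}
Let $p$ be odd. If every minimal element of $G$ is admissible, then $p\nmid|G:G^\circ|$.
\end{prop}

\begin{proof}
Suppose not, and take $\Lambda$, $L$ and $K$ as above. Choose a refinement $\Gamma$ of $\Lambda$ with as many blocks as possible such that $p$ divides $|G_\Gamma|$, and let $\sigma\in G_\Gamma$ have order $p$. The orbits of every non-trivial $p$-element of $G_\Gamma$ are the blocks of $\Gamma$. Thus $G_\Gamma=G_\sigma$, and a Sylow $p$-subgroup of this group acts freely on a block of size $p$. So $\sigma$ is minimal, hence admissible, and $\sigma\in K$.

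Let $P$ be a Sylow $p$-subgroup of $L$ containing $\sigma$, and let $g\in P\setminus K$. Let $B$ be a block of $\Lambda$ on which $\sigma$ acts non-trivially. By \eqref{full}, $g$ acts on $B$ as a single cycle, of length $pq$ say, where $q$ is a power of $p$. This cycle generates its own centraliser in the symmetric group on $B$. The centre of the $p$-group induced by $P$ on $B$ therefore contains the permutation $z$ induced by $g^q$.

Label the orbits of $z$ as $B_i$ for $i\in\mathbb Z/q$, in such a way that $gB_i=B_{i+1}$. The element $\sigma$ permutes these orbits. It moves at most $2p<p^2$ points, so it preserves each $B_i$ and acts on it as $z^{a_i}$ for some $a_i\in\mathbb Z/p$. For every integer $s$, the element $g\sigma^s$ lies in $P\setminus K$, and its $q$th power acts on $B$ as
\[
z^{\,1+s\sum_ia_i}.
\]
By \eqref{full} this is never the identity, and so $\sum_ia_i=0$.

It follows that exactly two of the $a_i$ are non-zero. Write $\sigma=\sigma_1\sigma_2$, with $\sigma_1$ supported on $B_i$ and $\sigma_2$ on $B_{i+u}$, where $u\neq0$. Then $g^u\sigma g^{-u}=\sigma_2^{-1}\rho$, with $\rho$ supported on $B_{i+2u}$. As $q$ is odd, $B_{i+2u}$ differs from both $B_i$ and $B_{i+u}$. This contradicts Lemma \ref{commutator}.
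\end{proof}

\begin{prop}\label{even}
Let $p=2$. If $G$ is Cohen--Macaulay, then $|G:G^\circ|$ is odd.
\end{prop}

\begin{proof}
Suppose not, and take $\Lambda$, $L$ and $K$ as above. Both $L$ and $K$ are Cohen--Macaulay, by Proposition \ref{generated} and Lemma \ref{closure}$(a)$. By \eqref{full}, the blocks of $\Lambda$ are the orbits of $L$ and their sizes are powers of $2$. We apply Lemma \ref{sphere}, with $c=\sum_{B\in\Lambda}(|B|-1)$. A point $x\in\Sigma$ is non-constant on some block, so $L_x=G_\Gamma$ and $K_x=(G^\circ)_\Gamma$ for a proper refinement $\Gamma$ of $\Lambda$. Hence $|L_x:K_x|$ is odd, as the lemma requires.

Suppose that $L/K$ has a generalised quaternion Sylow $2$-subgroup. Then $\HH^3(L/K,k)\neq0$, so $c\leq4$, and $L$ embeds in $\W_4\times\W_2$ or in $(\W_2)^4$. A $2$-subgroup of either group has at most four elements of order greater than $2$. It cannot map onto a generalised quaternion group, which has at least six.

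So the Sylow $2$-subgroups of $L/K$ are cyclic. Then $\HH^1(L/K,k)\neq0$ and $c\leq2$. Thus $L$ is either generated by transpositions, each of which generates an atom, or it has order $2$ and is itself an atom. In both cases $L=K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
For every $p$, condition $(iv)$ implies $(ii)$ by Proposition \ref{generated} and Lemma \ref{closure}$(b)$, and $(ii)$ implies $(iii)$ by Lemma \ref{closure}$(a)$ and Proposition \ref{atom}. For odd $p$, condition $(iii)$ implies $(iv)$ by Proposition \ref{odd}. For $p=2$, condition $(ii)$ implies $(iv)$ by Proposition \ref{even}. For $p\geq5$, conditions $(i)$ and $(ii)$ are equivalent by Corollary \ref{top}.
\end{proof}

\begin{rmk}\label{small}
Condition $(i)$ does not imply $(ii)$ for $p\leq3$. For $p=2$, the group $\langle(1,2,3,4)\rangle$ fails $(iv)$, although every simple $k\W_4$-module is a Specht module. For $p=3$, the group $\langle(1,2,3)(4,5,6)\rangle$ fails $(iv)$. Its permutation module is induced from $\W_3\times\W_3$, whose simple modules are outer tensor products of Specht modules, and so it has a Specht filtration by \cite{JP}.
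\end{rmk}

\section{Consequences for Foulkes modules}\label{sec7}

Let $\mu=(m_1^{n_1},\dots,m_\ell^{n_\ell})$ be a partition of $d$ with $m_1>\dots>m_\ell$. The \emph{generalised Foulkes module} labelled by $\mu$ is $\M(G)$ for $G=\prod_i\W_{m_i}\wr\W_{n_i}$. Theorem A is the case $\ell=1$ of the following result.

\begin{thm}\label{foulkes}
The group $\prod_i\W_{m_i}\wr\W_{n_i}$ is Cohen--Macaulay if and only if $n_i<p$ whenever $m_i\geq3$. For $p\geq5$, this holds if and only if the generalised Foulkes module labelled by $\mu$ has a Specht filtration.
\end{thm}

\begin{proof}
Suppose that $m_i\geq3$ and $n_i\geq p$. View the $i$th factor as acting on an $n_i\times m_i$ array, and let $\sigma$ rotate $p$ of the rows while preserving every column. An element of $G_\sigma$ permutes these rows and preserves the columns, so $G_\sigma\cong\W_p$. Thus $\sigma$ is minimal, but $t(\sigma)=m_i\geq3$. By Proposition \ref{atom} and Lemma \ref{closure}$(a)$, the group is not Cohen--Macaulay.

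For the converse it suffices to treat one factor $\W_m\wr\W_n$. If $m=1$ or $n<p$, then it contains a Young subgroup of index prime to $p$. If $m=2$ and $p$ is odd, then the diagonal $\W_n$ has index $2^n$. In these cases Lemma \ref{closure} applies. If $m=p=2$, then Theorem \ref{BMthm} applies. The last statement follows from Corollary \ref{top}.
\end{proof}

The corresponding statement for plethysms holds in all characteristics. The case $m=2$ is classical; see \cite{Boffi}.

\begin{cor}
Let $\dim V\geq mn$. The ${\rm GL}(V)$-module $\Sym^n(\Sym^mV)$ has a good filtration if and only if $m\leq2$ or $n<p$.
\end{cor}

\begin{proof}
Its contravariant dual is $(V^{\otimes mn})^{\W_m\wr\W_n}\cong\cG(\M(\W_m\wr\W_n))$. Now apply Theorems \ref{criterion} and \ref{foulkes}.
\end{proof}

We now return to the partition algebra. The standard $P_r(\delta)$-module $\Delta_r(\varnothing)$ restricts to the permutation module of $\W_r$ on all set-partitions of $\{1,\dots,r\}$. The depth quotient of \cite{BP}, whose ordinary character records the stable plethysm coefficients, is the permutation module on the set-partitions with no singleton block.

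\begin{cor}
Let $p\geq5$. As a $k\W_r$-module, $\Delta_r(\varnothing)$ has a Specht filtration if and only if $r<3p$. The depth quotient has a Specht filtration if and only if $r<3p$ or $r=3p+1$.
\end{cor}

\begin{proof}
Both modules are direct sums of generalised Foulkes modules. By Theorem \ref{criterion}, a direct sum has a Specht filtration if and only if each summand does. A partition of $r$ in which some part greater than $2$ occurs at least $p$ times exists exactly when $r\geq3p$. For $r=3p+1$ the only one is $(3^p,1)$. For every other $r\geq3p$, adjoining a part $r-3p$ to $(3^p)$ gives one with no part equal to $1$.
\end{proof}

Finally, we answer Wildon's question for primitive groups: once $p$ divides the order of the group, a Specht filtration is the exception.

\begin{cor}
Let $p\geq5$, and let $G\leq\W_d$ be a primitive group of order divisible by $p$ which does not contain $\Alt_d$. Then $\M(G)$ has no Specht filtration unless $d\in\{p,\,p+1,\,p+2,\,2p,\,2p+1,\,2p+2\}$.
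\end{cor}

\begin{proof}
If $\M(G)$ has a Specht filtration, then $G$ contains an admissible element by Theorem B. The result follows from Theorem \ref{jordan}.
\end{proof}

\end{document}
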